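\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\Lip}{Lip}

\title{Intervals in the distance sets of \\ conformally generated fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the distance set of a graph-directed self-conformal set in $\R^d$ contains an interval whenever the set has Hausdorff dimension greater than one. No assumption is made on separation, rotations or non-linearity. The threshold is the same in every ambient dimension and cannot be lowered.
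\end{abstract}

\section{Introduction}

This article is about the distances determined by fractals which are generated by conformal contractions and a subshift of finite type. Fraser and Pollicott \cite{FP} proved that if such a set lies in the plane and has Hausdorff dimension greater than one, then its distance set has Hausdorff dimension one. We show that the distance set contains an interval, and that this remains true in $\R^d$ with the same threshold of one.

\subsection{Distance sets}

For $F\subset\R^d$ and $y\in\R^d$ write
\[
D(F)=\{|x-y|:x,y\in F\},\qquad D_y(F)=\{|x-y|:x\in F\}.
\]
Falconer's conjecture \cite{Fa} asserts that $D(F)$ has positive Lebesgue measure if $F$ is compact and $\dimH F>d/2$. It was recently proved by OpenAI \cite{OA}. Burstein, Iosevich and Yavicoli \cite{BIY} showed further that $D(F)$ carries a measure with an $L^p$ density for some $p>1$. For general sets the exponent $d/2$ is optimal.

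These results do not produce intervals. To our knowledge the best dimensional condition for that is still the following.

\begin{thm}[Mattila--Sj\"olin \cite{MS}]
If $F\subset\R^d$ is compact and $\dimH F>(d+1)/2$, then $D(F)$ has non-empty interior.
\end{thm}

Below this threshold, intervals are known under extra hypotheses, for example for products of thick Cantor sets \cite{MT}.

The study of distance sets of self-similar sets began with Orponen \cite{O1}, who treated the plane using the projection theory of Hochman and Shmerkin \cite{HS}. B\'ar\'any \cite{Ba} proved that $\dimH D(F)=1$ for self-similar sets in $\R^3$ of dimension greater than one which are generated by homotheties. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} have obtained dimension estimates for projections and pinned distances when the directions or pins are spread out. Algom, Rodriguez Hertz and Wang \cite{ARW} proved that all projections of non-linear planar self-conformal measures of dimension greater than one are absolutely continuous.

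\subsection{Our setting}

Let $d\geq2$, let $U\subset\R^d$ be bounded, open and convex, and let $X=\overline U$. A \emph{conformal system} is a finite family $\{S_i\}_{i\in\mathcal I}$ of contractions of $X$ which are conformal on $U$ and have bounded distortion. Thus the maps are holomorphic or anti-holomorphic if $d=2$ and M\"obius if $d\geq3$, and there is $L\geq 1$ such that
\[
\Lip^+(S_w)\leq L\Lip^-(S_w)
\]
for all finite words $w$. Here $S_w=S_{w_0}\circ\dots\circ S_{w_{k-1}}$, and $\Lip^\pm$ denote the upper and lower Lipschitz constants.

Let $A$ be an irreducible $0$--$1$ matrix indexed by $\mathcal I$, let $\Sigma_A$ be the corresponding transitive subshift of finite type, let $\Pi:\Sigma_A\to X$ be the coding map, and put $F_A=\Pi(\Sigma_A)$. We assume that $F_A$ meets $U$. For similarities this can be arranged by enlarging $U$, and in the plane it is automatic when $\dimH F_A>1$. No separation condition is imposed.

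\section{Results}

\subsection{Distance sets of conformally generated fractals}

\begin{thm}\label{main}
Consider a conformal system in $\R^d$ and a transitive subshift of finite type.
\begin{itemize}
\item[(1)] If $\dimH F_A>1$, then $D(F_A)$ contains an interval. In fact there are probability measures $\mu,\mu'$ on $F_A$ such that the distribution of $|x-y|$ under $\mu\times\mu'$ has a H\"older continuous density.
\item[(2)] If $\dimH F_A>1$, then $D_y(F_A)$ has positive Lebesgue measure for $\mu'$-almost every $y$.
\item[(3)] In all cases, $\dimH D(F_A)\geq\min\{1,\dimH F_A\}$.
\end{itemize}
\end{thm}

Part (1) is the main result. It strengthens \cite[Theorem 2.7]{FP} from full dimension to non-empty interior and extends it from the plane to $\R^d$. For these sets it replaces the Mattila--Sj\"olin exponent $(d+1)/2$ by $1$. When $d\geq3$ and $1<\dimH F_A\leq d/2$, even positivity of the measure of $D(F_A)$ lies outside the range of \cite{OA}.

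Parts (2) and (3) are by-products of the proof. In the plane, (2) follows from a theorem of Liu on sets with equal Hausdorff and packing dimension, see \cite{GLW}. Part (3) is close in spirit to \cite{Ba,CSWZ}.

The theorem covers all self-similar and graph-directed self-similar sets, with arbitrary overlaps. As in \cite{FP}, one may also apply it to subsets. This gives intervals for Julia sets of hyperbolic dimension greater than one and for Schottky limit sets of dimension greater than one.

The threshold cannot be lowered. Let $F$ be the set of numbers in $[0,1]$ with digits $0,\dots,m-1$ in base $2m$, placed on a line in $\R^d$. Then $\dimH F=\log m/\log 2m$, which tends to $1$ as $m\to\infty$, whereas $\dimH D(F)\leq\log(2m-1)/\log 2m<1$.

We also strengthen \cite[Corollary 2.9]{FP}. For $C\subset S^1$, let $D_C(F)$ be the set of distances $|x-y|$ with $x,y\in F$ and $(x-y)/|x-y|\in C$.

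\begin{cor}\label{arcs}
If $d=2$, $\dimH F_A>1$ and $C\subset S^1$ has non-empty interior, then $D_C(F_A)$ contains an interval.
\end{cor}

\subsection{Recurrent sets}

The proof uses only one feature of conformal systems. A map $\psi:E\to\R^d$ is an \emph{$\eta$-copy} of \emph{ratio} $\lambda>0$ if
\[
|\psi(x)-\psi(x')-\lambda(x-x')|\leq\eta\lambda|x-x'|\qquad(x,x'\in E).
\]
We use the same name for the image $\psi(E)$.

\begin{defn}
A compact set $E\subset\R^d$ is \emph{recurrent} if for every $\eta>0$ there is $c>0$ such that, for all $x\in E$ and $0<r\leq1$, the set $E\cap B(x,r)$ contains an $\eta$-copy of $E$ of ratio at least $cr$.
\end{defn}

\begin{thm}\label{general}
Let $E\subset\R^d$ be recurrent, and suppose that $F\subset\R^d$ contains an $\eta$-copy of $E$ for every $\eta>0$. Then statements (1)--(3) of Theorem \ref{main} hold for $F$, with the upper box dimension $\dimB E$ in place of $\dimH F_A$.
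\end{thm}

We will prove Theorem \ref{general} and Corollary \ref{arcs} in Section \ref{generalproof}. Theorem \ref{main} follows from Theorem \ref{general} and the next proposition, which we will prove in Section \ref{recproof}.

\begin{prop}\label{rec}
There is a recurrent set $E$ with $\dimH E=\dimH F_A$ such that $F_A$ contains an $\eta$-copy of $E$ for every $\eta>0$.
\end{prop}

Our method does not decide whether $D(F_A)$ contains an interval when $\dimH F_A=1$, whether some pinned distance set contains an interval, or whether Ahlfors regularity can replace recurrence.

The strategy is to find two Cantor sets in $F$ whose slices by the relevant spheres all have almost the expected size. This bounds the part of the distance measure at frequency $\Lambda$, uniformly, by an arbitrarily small power of $\Lambda$. A fixed negative power is then gained from cancellation between a slice of the first set and a slice of the second. For $d\geq3$ two slices could be orthogonal, so we first force them to branch in a common direction.

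Several ideas are borrowed. Propagating a projection estimate from one scale to all scales and all nearby directions comes from \cite{PS,HS}, and its use for distance sets from \cite{O1}. Proposition \ref{typical} is a relative of Orponen's theorem on projections of Ahlfors regular planar sets \cite{O2}, which is also proved by repeatedly lowering a multiplicity exponent. Lemma \ref{fft} is a form of the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}. Combining nearly full dimension with a small power saving is the principle of \cite{Sh}, and our recurrence property is in the spirit of \cite{MY}. None of these results is used as a black box.

\section{Proofs}

Until Section \ref{recproof}, $E$ is a recurrent set with $\dimB E>0$. We normalise so that $\diam E=1$ and $0\in E$, and let $V$ be the linear span of $E$. Constants implied by $\lesssim$ and $\asymp$ may depend on objects already fixed, but not on the varying scales or on the finite sets being counted.

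For a finite set $S$, the \emph{spread} $\spr S$ is its diameter divided by the least distance between two of its points, with $\spr S=1$ if $\#S\leq1$. A \emph{difference} of $S$ is a vector $x-x'$ with $x\neq x'$ in $S$. We say that $S$ is
\begin{itemize}
\item \emph{$(e,\varepsilon)$-flat} if every difference is within angle $\varepsilon$ of the hyperplane $e^\perp$;
\item \emph{$(v,\varphi)$-free} if no difference is within angle $\varphi$ of $\pm v$.
\end{itemize}
For $\eta\leq1/100$, an $\eta$-copy changes the direction of each difference by at most $2\eta$, and changes the spread by a factor of at most $2$.

\subsection{Trees}

A \emph{$(b,\delta)$-tree} is a compact set $K=K_\emptyset$ together with non-empty compact \emph{cells} $K_w$, indexed by the finite words on $b\geq2$ letters, such that
\[
K_w=\bigcup_iK_{wi},\qquad\diam K_w\leq\delta^{|w|},\qquad\dist(K_{wi},K_{wi'})\geq100\,\delta^{|w|+1}\quad(i\neq i').
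\]
The cell $K_w$ has \emph{level} $|w|$, and the $K_{wi}$ are its \emph{children}. The \emph{dimension} $s$ of the tree is given by $b=\delta^{-s}$, and its \emph{natural measure} gives mass $\delta^{sn}$ to each cell of level $n$. Each rescaled cell $\delta^{-|w|}K_w$ is again a $(b,\delta)$-tree. By \emph{regrouping} $k$ levels into one, we may also view $K$ as a $(b^k,\delta^k)$-tree.

Suppose that a non-empty set $S\subset K$ meets each cell of level $n$ at most once. For $x\in S$, let $d_j(x)$ be the number of children of the level $j$ cell containing $x$ which meet $S$. Then $\sum_{x\in S}\prod_{j<n}d_j(x)^{-1}=1$, so
\begin{equation}\label{kraft}
\#S\leq\max_{x\in S}\prod_{j<n}d_j(x).
\end{equation}

\begin{lma}\label{replicate}
For each $0<\eta\leq1/100$ there is $c(\eta)\in(0,1)$ with the following property. Let $P\subset E$ be $\rho$-separated with $\#P\geq2$, and let $\delta=c(\eta)\rho$. Then $E$ contains a $(\#P,\delta)$-tree $K$ with alphabet $P$ such that, for every $w$,
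\begin{itemize}
\item[(a)] $\dist(K_{wp},K_{wp'})\geq\delta^{|w|+1}/\eta$ for $p\neq p'$;
\item[(b)] for any choice of points $z_p\in K_{wp}$, the map $p\mapsto z_p$ is an $\eta$-copy of ratio at least $\delta^{|w|+1}$.
\end{itemize}
\end{lma}

\begin{proof}
Let $c\leq1$ be the recurrence constant for $\eta/2$, and put $c(\eta)=c\eta/16$. Start from any $x_\emptyset\in E$. Given $x_w\in E$, take an $(\eta/2)$-copy $\psi_w:E\to E\cap B(x_w,\delta^{|w|}/4)$ of ratio $\lambda_w\geq c\delta^{|w|}/4$, and put $x_{wp}=\psi_w(p)$. Let $K_w$ be the set of limits of these points along infinite words beginning with $w$. Then $K_w\subset B(x_w,\delta^{|w|}/2)$. Hence $z_p-z_{p'}$ differs from $\psi_w(p)-\psi_w(p')$ by at most $\delta^{|w|+1}\leq\eta\lambda_w\rho/4$. This gives (b), and then (a).
\end{proof}

We say that such a tree is \emph{modelled on $P$ with accuracy $\eta$}. It has two further properties.
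\begin{itemize}
\item[(T1)] If every $(e,\varepsilon+2\eta)$-flat subset of $P$ has at most $\delta^{-a}$ points, then every finite $(e,\varepsilon)$-flat $S\subset K$ satisfies $\#S\lesssim(\spr S)^a$. The same holds if we consider only subsets of $P$ which are also $(v,\varphi-2\eta)$-free and subsets of $K$ which are also $(v,\varphi)$-free.
\item[(T2)] Every finite $S\subset K$ with $\spr S\leq1/(2\eta)$ is an $\eta$-copy of a subset of $P$.
\end{itemize}
Property (T1) follows from (b) and \eqref{kraft}, since $S$ can branch on only $\log\spr S/\log(1/\delta)+O(1)$ levels. For (T2), take the smallest cell containing $S$. By (a), each of its children contains at most one point of $S$, and so (b) applies.

Taking $P$ to be a large separated subset of $E$, we see that $E$ contains trees of dimension greater than any given number below $\dimB E$.

We next fix a set of directions. Choose a finite set $P\subset E$ which affinely spans $V$. For each unit vector $v\in V$, some $p,p'\in P$ have $|(p-p')\cdot v|\gtrsim1$. Take a tree modelled on $P$ with high accuracy, and take two distinct points $x_0,z_0\in E$. Place a sufficiently accurate copy of the tree in a small neighbourhood of $z_0$ in $E$, and subtract $x_0$. We obtain a compact set
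\[
Y\subset(E-x_0)\setminus\{0\}
\]
with nested cells $Y_u$, a natural measure $\nu$, and constants $\delta_Y,c_Y\in(0,1)$ such that $\diam Y_u\leq\delta_Y^{|u|}$. Moreover, for each $u$ and each unit vector $v\in V$ there are letters $i\neq i'$ with
\begin{equation}\label{span}
|(y-y')\cdot v|\geq c_Y\delta_Y^{|u|}\qquad(y\in Y_{ui},\ y'\in Y_{ui'}).
\end{equation}
Note that $|y|\leq1$ for all $y\in Y$.

\subsection{Estimates for exponential sums}

All matrix norms are $\ell^2\to\ell^2$ operator norms.

\begin{lma}\label{fft}
Given $b\geq2$ and $0<\theta<1$, there are $\eta_*,\kappa>0$ with the following property. Let $R_1,\dots,R_r>0$ satisfy $R_{k+1}\leq\eta_*R_k$. Let $x_\omega,y_\tau\in\R^d$ be indexed by $\omega\in\{0,1\}^r$ and $\tau\in\{1,\dots,b\}^r$, and suppose that for every $k$:
\begin{itemize}
\item[(i)] $|x_\omega-x_{\omega'}|\leq R_k$ if $\omega,\omega'$ agree before position $k$, and $|y_\tau-y_{\tau'}|\leq1/R_k$ if $\tau,\tau'$ agree after position $k$;
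\item[(ii)] if $\omega,\omega'$ first differ at position $k$ and $\zeta$ is a word of length $r-k$, then there are letters $i\neq i'$ such that $|(x_\omega-x_{\omega'})\cdot(y_\tau-y_{\tau'})|\geq\theta$ whenever $\tau$ ends in $i\zeta$ and $\tau'$ ends in $i'\zeta$.
\end{itemize}
Then the matrix $(e^{ix_\omega\cdot y_\tau})$ has norm at most $(1-\kappa)^r(2b)^{r/2}$.
\end{lma}

\begin{proof}
Write $x^k=x_{\omega_1\dots\omega_k0\dots0}$ and $y^l=y_{1\dots1\tau_l\dots\tau_r}$. Translating either set multiplies rows or columns by unimodular numbers, so we may assume that $x^0=y^{r+1}=0$. Put $u_k=x^k-x^{k-1}$ and $w_l=y^l-y^{l+1}$. Then $|u_k|\leq R_k$, $|w_l|\leq1/R_l$, and
\[
x_\omega\cdot y_\tau=\sum_lx^l\cdot w_l+\sum_{k>l}u_k\cdot w_l.
\]

The matrix with entries $\exp(i\sum_lx^l\cdot w_l)$ factorises as $U_r\cdots U_1$, as in the fast Fourier transform. Here $U_l$ takes a function of $(\omega_1,\dots,\omega_{l-1},\tau_l,\dots,\tau_r)$, multiplies it by $\exp(ix^l\cdot w_l)$ and sums over $\tau_l$, producing a function of $(\omega_1,\dots,\omega_l,\tau_{l+1},\dots,\tau_r)$. Thus $U_l$ is a direct sum of $2\times b$ matrices with unimodular entries. By (i) and (ii), the inner product of the two rows of such a matrix contains two terms whose phases differ by an amount in $[\theta,1]$. Its modulus is therefore at most $b-2+2\cos(\theta/2)$, and so
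\[
\|U_l\|^2\leq2b-2(1-\cos(\theta/2)).
\]

Multiplying a matrix entrywise by $f(\omega)g(\tau)$ increases its norm by a factor of at most $\sup|f|\sup|g|$. Expanding the exponential, entrywise multiplication by $\exp(iu_k\cdot w_l)$ therefore costs a factor of at most $\exp(d\eta_*^{k-l})$. The total cost over $k>l$ is at most $\exp(2dr\eta_*)$. The result follows if $\eta_*$ is small enough.
\end{proof}

Let $q\geq2$ be an integer and $\Gamma$ a symmetric set of directions. A \emph{skeleton} with set of levels $J\subset\{0,\dots,n-1\}$ is a set $\{x_\omega:\omega\in\{0,1\}^J\}$ such that, if $\omega$ and $\omega'$ first differ at $j\in J$, then
\[
q^{-j-1}\leq|x_\omega-x_{\omega'}|\leq\sqrt d\,q^{-j}
\]
and $x_\omega-x_{\omega'}$ is within angle $1/10$ of $\Gamma$. For any $J'\subset J$, fixing the coordinates outside $J'$ partitions the skeleton into skeletons with set of levels $J'$. Put $C_d=2(100d)^d$.

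\begin{lma}\label{skeleton}
Let $Z\subset\R^d$ have diameter at most $1$, with distinct points more than $\sqrt d\,q^{-n}$ apart. Suppose that every $S\subset Z$ with $\spr S\leq\sqrt d\,q$ has at most $M_1$ points, and has at most $M_0\leq M_1$ points if none of its differences has direction in $\Gamma$. Then for any $0\leq k\leq n$, the set $Z$ is a disjoint union of skeletons with more than $k$ levels and a remainder with at most $C_d^nM_1^kM_0^{n-k}$ points.
\end{lma}

\begin{proof}
We may remove skeletons one at a time, so it suffices to find one such skeleton when $\#Z>C_d^nM_1^kM_0^{n-k}$. Place $Z$ in a unit cube and subdivide $q$-adically. Pigeonholing the positions of the cubes modulo $100d$ at each level, we retain a proportion $(100d)^{-dn}$ of the points so that any two occupied cubes of the same level are at least $100d-1$ side lengths apart.

Now take $j=n-1,\dots,0$ in turn. Call an occupied cube of level $j$ \emph{split} if it contains two remaining points which lie in different children and whose difference has direction in $\Gamma$. Keep either the split cubes or the others, whichever contain more points. Later steps remove only whole cubes of coarser levels, so they do not change the status of a surviving cube. Let $J$ be the set of levels at which the split cubes were kept.

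Choosing one point in each occupied child of a cube gives a set of spread at most $\sqrt d\,q$. Hence $\#Z\leq C_d^nM_1^{\#J}M_0^{n-\#J}$, and so $\#J>k$. Descend from the top, choosing two children which witness the splitting at levels in $J$, and one occupied child at the other levels. By the separation of the cubes, the resulting points form a skeleton.
\end{proof}

In the next two lemmas, $\beta$ does not depend on the constants implied in the hypotheses.

\begin{lma}\label{gain1}
For $0<a\leq d$ there is $\beta>0$ with the following property. Let $Z\subset V$ have diameter at most $1$ and separation $\gtrsim1/N$, and let $M\geq\max\{\#Z,N^a\}$. If $\delta_Y^{|u|}\asymp1/N$ and $|\xi|\asymp N^2$, then for all complex numbers $c_x$,
\[
\frac1{\nu(Y_u)}\int_{Y_u}\Big|\sum_{x\in Z}c_xe^{i\xi x\cdot y}\Big|^2d\nu(y)\lesssim N^{-2\beta}M\sum_{x\in Z}|c_x|^2.
\]
\end{lma}

\begin{proof}
Fix $q\geq3\sqrt d$ with $C_d\leq q^{a/4}$. Apply Lemma \ref{skeleton} with $q^n\asymp N$, with $\Gamma$ the set of all directions, and with $M_1=q^{2d}$, $M_0=1$ and $k=an/(8d)$. The remainder has $\lesssim N^{a/2}$ points, so by Cauchy--Schwarz it contributes $\lesssim N^{-a/2}M\sum|c_x|^2$.

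Let $\eta_*,\kappa$ come from Lemma \ref{fft} for the alphabet of $Y$ and $\theta=c_Y\delta_Y/(\sqrt d\,q)$. Fix an integer $H$ with $q^{-H}\leq\min\{\eta_*,\delta_Y\}$. Let $l(j)$ be the least integer $l$ with $\sqrt d\,|\xi|q^{-j}\delta_Y^l\leq1$. Then $l(j)\geq|u|$ for all $j\leq n-O(1)$. From the levels of a given skeleton, choose such levels $j_1<\dots<j_r$ with gaps at least $H$ and $r\geq k/H-O(1)$. Split the skeleton into skeletons with these levels.

Fix all digits of $y\in Y_u$ except those in the distinct positions $l(j_1)+1,\dots,l(j_r)+1$. This writes the normalised restriction of $\nu$ to $Y_u$ as an average of uniform measures on sets $\{y_\tau\}$. Lemma \ref{fft} applies to each smaller skeleton and the points $\xi y_\tau$, with scales $\sqrt d\,q^{-j_1},\dots,\sqrt d\,q^{-j_r}$; condition (ii) follows from \eqref{span}. So the sum over each smaller skeleton $Z_0$ has normalised $L^2$ norm at most
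\[
(1-\kappa)^r(\#Z_0)^{1/2}\Big(\sum_{x\in Z_0}|c_x|^2\Big)^{1/2}.
\]
Now sum over all the skeletons using the triangle inequality and Cauchy--Schwarz.
\end{proof}

\begin{lma}\label{gain2}
Let $\alpha>\gamma>0$, and let $q$ be an integer with $C_d\leq q^{\gamma/100}$. There is $\beta>0$ with the following property. Let $v$ be a unit vector, and let $Z,Z'\subset\R^d$ have diameter at most $1$ and separation $\gtrsim1/N$. Suppose that every subset $S$ of $Z$ or of $Z'$ with $\spr S\leq\sqrt d\,q$ satisfies
\begin{equation}\label{branch}
\#S\leq q^{\alpha+\gamma/50},\qquad\text{and}\qquad\#S\leq q^{\alpha-\gamma+\gamma/50}\ \text{ if $S$ is $(v,1/4)$-free}.
\end{equation}
If $M\geq\max\{\#Z,\#Z',N^{\alpha-\gamma/10}\}$ and $|\xi|\asymp N$, then the matrix $(e^{i\xi x\cdot y})_{x\in Z,\,y\in Z'}$ has norm $\lesssim N^{-\beta}M$.
\end{lma}

\begin{proof}
Apply Lemma \ref{skeleton} to both sets, with $q^n\asymp N$, with $k=3n/4$, and with $\Gamma$ the set of directions within angle $1/4$ of $\pm v$. Each remainder has $\lesssim N^{\alpha-\gamma/5}\leq N^{-\gamma/10}M$ points. The rows and columns which they index therefore contribute $\lesssim N^{-\gamma/20}M$ to the norm.

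Let $\eta_*,\kappa$ come from Lemma \ref{fft} with $b=2$ and $\theta=1/(2dq^3)$, and fix $H$ with $q^{-H}\leq\eta_*$. Let $\ell=n+O(1)$ be the least integer with $d|\xi|q^{-\ell}\leq1$. Take a skeleton in $Z$ and a skeleton in $Z'$, with sets of levels $J$ and $J'$. At least $n/2-O(1)$ levels $j\in J$ have $\ell-j\in J'$. Choose $r\geq n/(2H)-O(1)$ of them with gaps at least $H$, and split the two skeletons into skeletons with the chosen levels $j$ and $\ell-j$ respectively.

The cosine of the angle between a difference of the first skeleton and a difference of the second has modulus at least $\cos(7/10)>3/4$. Hence Lemma \ref{fft} applies to each pair of smaller skeletons, with scales $\sqrt d\,q^{-j}$, after the second one is multiplied by $\xi$.

Finally, if every block $Z_0\times Z_0'$ of a partitioned matrix has norm at most $g\sqrt{\#Z_0\,\#Z_0'}$, then the whole matrix has norm at most $g\sqrt{\#Z\,\#Z'}$. Apply this first to each pair of skeletons and then to their unions.
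\end{proof}

We will also use two standard inequalities, which follow by comparison with a Fej\'er kernel. If $m$ is a finite positive measure on $\R$ and $|g|\leq1$, then
\begin{align}
\int_{|\xi|\leq2\Lambda}|\widehat{gm}(\xi)|^2\,d\xi&\lesssim\Lambda\,m(\R)\sup_tm\big([t-1/\Lambda,t+1/\Lambda]\big),\label{fejer1}\\
(m\times m)\{|t-t'|\leq r\}&\lesssim r\int_{|\xi|\leq1/r}|\widehat m(\xi)|^2\,d\xi.\label{fejer2}
\end{align}

Lastly, suppose that $|\xi|\lesssim\Lambda$ and that $u,w$ are vector valued functions with $\sup|u|\sup|w|\lesssim1/\Lambda$. Taylor expansion gives
\begin{equation}\label{taylor}
e^{i\xi u(x)\cdot w(y)}=\sum_kc_k\,g_k(x)\,g_k'(y)\,h_k(\xi),\qquad|g_k|,|g_k'|,|h_k|\leq1,\quad\sum_k|c_k|\lesssim1.
\end{equation}
Such a factor may therefore be dropped from any estimate which allows arbitrary bounded weights.

\subsection{Slices in typical directions}

For a tree with natural measure $\mu$, put $m(x,y,r)=\mu\{x':|(x'-x)\cdot y|\leq r\}$.

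\begin{prop}\label{typical}
Fix $b$ and $\delta_0$, and let $s$ be the dimension of a $(b,\delta_0)$-tree. For every $a>\max\{s-1,0\}$,
\begin{equation}\label{Pa}
(\mu\times\nu)\{(x,y):m(x,y,r)>r^{s-a}\}\to0\qquad\text{as }r\to0,
\end{equation}
uniformly over all $(b,\delta_0)$-trees in $V$.
\end{prop}

We first record what \eqref{Pa} says about individual levels. Regroup the tree so that it has ratio $\delta=\delta_0^k$. Let $D_j(x,y)$ be the number of children of the level $j$ cell containing $x$ which meet the slab $\{x':|(x'-x)\cdot y|\leq3\delta^{j+1}\}$. Call step $j$ \emph{$a$-heavy} for $(x,y)$ if $D_j(x,y)>\delta^{-a}$.

Suppose that \eqref{Pa} holds for some exponent smaller than $a$, and let $\eta>0$. We have $D_j\leq\delta^{-s}m(\cdot,y,4\delta)$, where $m$ is computed in the rescaled cell. So for all sufficiently small $\delta$, each step is $a$-heavy with probability at most $\eta^2$. By Markov's inequality, for every $n$,
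\begin{equation}\label{heavy}
(\mu\times\nu)\{(x,y):\text{more than $\eta n$ of the first $n$ steps are $a$-heavy}\}\leq\eta.
\end{equation}

\begin{proof}[Proof of Proposition \ref{typical}]
Statement \eqref{Pa} is trivial for $a=s$ and becomes weaker as $a$ increases. Let $a_0$ be the infimum of the exponents $a>\max\{s-1,0\}$ for which it holds, and suppose that $a_0>\max\{s-1,0\}$. Let $\beta$ be given by Lemma \ref{gain1} for $a_0$. Choose $a>a_0$ so close to $a_0$ that
\[
a_1:=\max\Big\{a-\beta,\ \frac{a+s-1}2\Big\}<a_0,
\]
and choose $a_2$ with $\max\{a_1,0\}<a_2<a_0$. Note that $a_1>s-1$. We will obtain a contradiction by proving \eqref{Pa} for $a_2$.

Fix $\eta>0$ with $2s\eta<a_2-a_1$, and regroup so that \eqref{heavy} holds. Given a small $r$, let $\delta^n\leq r<\delta^{n-1}$. Partition $Y$ into cells $Y'$ of a fixed level, of diameter at most $\delta$. By \eqref{heavy}, we can choose $y'\in Y'$ in each of them so that the sets
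\[
G=G(Y')=\{x:\text{at most $\eta n$ of the first $n$ steps are $a$-heavy for }(x,y')\}
\]
satisfy $\sum_{Y'}\nu(Y')\mu(K\setminus G)\leq\eta$. Fix $Y'$ and put $\mu_*=\mu|_G$.

Let $y\in Y'$ and $\delta^n\leq\rho\leq R\leq1$. Suppose that $S\subset G$ has diameter at most $R$ and separation $\gtrsim\rho$, and lies in a slab $\{|x\cdot y-t|\leq\rho\}$. If $\delta^{j+1}\geq2\rho$, then any two points of $S$ in a common cell of level $j$ satisfy $|(x-x')\cdot y'|\leq2\delta^{j+1}$. Thus $d_j(x)\leq D_j(x,y')$ at these levels, and \eqref{kraft} gives
\begin{equation}\label{count}
\#S\lesssim(R/\rho)^a\delta^{-s\eta n}.
\end{equation}
In particular, the part of such a slab in a set of diameter $R$ has $\mu_*$-measure $\lesssim\rho^s(R/\rho)^a\delta^{-s\eta n}$. By \eqref{fejer1}, for every $y\in Y'$,
\begin{equation}\label{low}
\int_{|\xi|\leq\delta^{-n/2}}|\widehat{\mu_*}(\xi y)|^2\,d\xi\lesssim\delta^{-n(1-s+a)/2}\,\delta^{-s\eta n}.
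\end{equation}

Now let $\delta^{-n/2}\leq\Lambda\leq\delta^{-n}$, and put $N=\Lambda^{1/2}$ and $M=CN^a\delta^{-s\eta n}$ for a large constant $C$. Take a cell $Y_u\subset Y'$ of the first level with $\delta_Y^{|u|}\leq1/N$, and a point $y_u\in Y_u$. Consider the cells $p$ of $K$ of the first level $j$ with $\delta^j\leq1/N$. In each one which meets $G$, choose a point $x_p\in p\cap G$. Sort these cells into groups $T$ according to the integer $\lfloor Nx_p\cdot y_u\rfloor$. By \eqref{count}, $\#T\leq M$.

Let $\mu_T$ be the restriction of $\mu_*$ to the cells in $T$. For $y\in Y_u$, groups whose indices differ by at least $5$ have images under $x\mapsto x\cdot y$ at distance at least $1/N=N/\Lambda$. Inserting a smooth cut-off and using the rapid decay of its Fourier transform, we obtain
\[
\int_{\Lambda/2\leq|\xi|\leq\Lambda}|\widehat{\mu_*}(\xi y)|^2\,d\xi\lesssim1+\sum_T\int_{\Lambda/4\leq|\xi|\leq2\Lambda}|\widehat{\mu_T}(\xi y)|^2\,d\xi.
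\]
For $x\in p$ write
\[
x\cdot y=x\cdot y_u+x_p\cdot(y-y_u)+(x-x_p)\cdot(y-y_u).
\]
The last term is removed by \eqref{taylor}. We are left with sums $\sum_{p\in T}\Phi_p(\xi)e^{-i\xi x_p\cdot(y-y_u)}$, where $\Phi_p(\xi)=\int_pg(x)e^{-i\xi x\cdot y_u}\,d\mu_*(x)$ and $|g|\leq1$. By \eqref{fejer1} and \eqref{count},
\[
\int_{|\xi|\leq2\Lambda}|\Phi_p(\xi)|^2\,d\xi\lesssim\Lambda\,\mu(p)\,M\Lambda^{-s}.
\]
Apply Lemma \ref{gain1} for each $\xi$ and $T$, sum over $T$, and average over the cells $Y_u$. This gives
\[
\frac1{\nu(Y')}\int_{Y'}\int_{\Lambda/2\leq|\xi|\leq\Lambda}|\widehat{\mu_*}(\xi y)|^2\,d\xi\,d\nu(y)\lesssim1+N^{-2\beta}M^2\Lambda^{1-s}\lesssim\Lambda^{1-s+a_1}\delta^{-2s\eta n}.
\]

Let $m_*$ be defined like $m$, with $\mu_*$ in place of $\mu$. Summing over dyadic $\Lambda$ and using \eqref{low} and \eqref{fejer2}, we get
\[
\frac1{\nu(Y')}\int_{Y'}\int m_*(x,y,r)\,d\mu_*(x)\,d\nu(y)\lesssim n\,r^{s-a_1-2s\eta}.
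\]
By Markov's inequality, the pairs $(x,y)$ with $x\in G$ and $m_*(x,y,r)>r^{s-a_2}/2$ have measure tending to $0$ as $r\to0$. Any other pair with $m(x,y,r)>r^{s-a_2}$ has either $x\notin G$ or $m(x,y,r)\leq2(m-m_*)(x,y,r)$. For fixed $y$, the points $x$ of the latter kind have measure at most $6\mu(K\setminus G)$, as one sees by covering their projection by intervals of radius $r$ centred at a maximal $r$-separated subset.

Hence the measure in \eqref{Pa} for $a_2$ is at most $7\eta+o(1)$, uniformly over all trees. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\begin{cor}\label{flat}
Let $K\subset E$ be a tree of dimension $s$ and let $Y_u$ be a cell of $Y$. Let $a>\max\{s-1,0\}$, $s'<s$ and $\eta_0>0$. Then there are $y\in Y_u$, $\varepsilon>0$ and a tree $\widetilde K\subset E$ of dimension greater than $s'$, modelled on a subset of $K$ with accuracy at most $\eta_0$, such that
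\[
\#S\lesssim(\spr S)^a\qquad\text{for all finite $(y,\varepsilon)$-flat }S\subset\widetilde K.
\]
\end{cor}

\begin{proof}
Choose $a'>\max\{s-1,0\}$ and $0<\eta<\nu(Y_u)/2$ with $a'+s\eta\leq a$. Regroup $K$ so that \eqref{heavy} holds for $a'$. For each $n$ there is then $y\in Y_u$ such that the points with at most $\eta n$ $a'$-heavy steps among the first $n$ have measure at least $1/2$.

Let $P$ consist of one such point from each cell of level $n$ which contains one. Then $P$ is $\delta^n$-separated and $\#P\geq\delta^{-sn}/2$. A $(y,\delta)$-flat subset of $P$ has $d_j(x)\leq D_j(x,y)$, so by \eqref{kraft} it has at most $\delta^{-an}$ points.

Let $\widetilde K$ be modelled on $P$ with accuracy $\min\{\eta_0,\delta/4,1/100\}$. Its ratio is $c\delta^n$ with $c$ independent of $n$, so its dimension exceeds $s'$ when $n$ is large. The conclusion follows from (T1) with $\varepsilon=\delta/2$.
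\end{proof}

\subsection{A tree whose slices branch in a fixed direction}

\begin{prop}\label{comb}
Suppose that $\dimB E>1$. Then there are $\alpha>\gamma>0$, a unit vector $v$, a point $y_1\in Y$, a number $\varepsilon_1>0$ and a tree $K^1\subset E$ of dimension at least $1+\alpha-\gamma/20$, such that every finite $(y_1,\varepsilon_1)$-flat $S\subset K^1$ satisfies
\[
\#S\lesssim(\spr S)^{\alpha+\gamma/100},
\]
and satisfies $\#S\lesssim(\spr S)^{\alpha-\gamma+\gamma/100}$ if it is also $(v,1/8)$-free.
\end{prop}

\begin{proof}
Fix a set of $L_d\geq d$ unit vectors, called \emph{labels}, such that every direction is within angle $1/20$ of one of them. Each label $v$ defines a partial order, in which $x\prec_vx'$ when $x'-x$ is within angle $1/20$ of $v$. Every finite set $Z$ contains a chain, for one of these orders, with at least $(\#Z)^{1/L_d}$ points. Indeed, as in the Erd\H os--Szekeres argument, a point of $Z$ is determined by the lengths of the longest chains ending at it in the $L_d$ orders.

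Take a tree $K\subset E$ of dimension $s>1$, and put
\[
\alpha=\frac{s-1}{2L_d},\qquad\gamma=\frac\alpha{2L_d},\qquad\sigma=\frac\gamma{100},\qquad\eta=\frac\sigma{2s},\qquad a=s-1+\sigma.
\]
Regroup $K$ as a $(b,\delta)$-tree, with $\delta$ so small that \eqref{heavy} and the inequalities below hold. Given $n$, choose $y\in Y$ such that the points with at most $\eta n$ $a$-heavy steps among the first $n$ have measure at least $1/2$.

\medskip
\emph{Combs.} Consider a cell of level $j$, and choose a base point in each of its children. Sort the children into at most $2/\delta$ \emph{columns} according to the integer $\lfloor\delta^{-j-1}x\cdot y\rfloor$, where $x$ is the base point. Call a child \emph{light} if it contains a point for which step $j$ is not $a$-heavy. The column of a light child has at most $\delta^{-a}$ members.

A \emph{comb} with label $v$ is a set of children obtained as follows. Take $\lfloor\delta^{-1+3\sigma}\rfloor$ columns whose indices are congruent modulo $5$, and take $\lfloor\delta^{-\alpha}\rfloor$ children in each whose base points form a $\prec_v$-chain. Write $B=\lfloor\delta^{-1+3\sigma}\rfloor\lfloor\delta^{-\alpha}\rfloor\leq b$ for the size of a comb.

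Any set of at least $\delta^\sigma b$ light children contains a comb. To see this, note that the columns containing fewer than $\delta^{1-s+\sigma}/4$ members of the set account for at most half of it. So at least $\delta^{-1+2\sigma}/2$ columns contain at least that many members. Each of these columns contains a chain of length $\lfloor\delta^{-\alpha}\rfloor$, and we may pigeonhole the label and the index modulo $5$.

Remove combs until fewer than $\delta^\sigma b$ light children remain. Divide all the remaining children into sets of size $B$, with at most one smaller set. The children of each cell are now partitioned into at most $2b/B$ classes, which we number.

\medskip
\emph{Selection.} Say that $j$ is a \emph{comb step} for $x$ if the cell of level $j+1$ containing $x$ belongs to one of the removed combs. At each step, this cell is light but outside the combs with probability at most $\delta^\sigma\leq\eta/4$. If it is not light, then the step is $a$-heavy for $x$. By Markov's inequality and the choice of $y$, at least $b^n/4$ cells of level $n$ have at least $(1-2\eta)n$ comb steps. For each such cell, some label occurs at $n/(2L_d)$ or more of these steps.

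Pigeonhole this label, which we call $v$, and also the sequence of $n$ class numbers. Taking one point from each surviving cell gives a $\delta^n$-separated set $P$ with
\[
\#P\geq\frac{(B/2)^n}{4L_d}\geq\delta^{-n(1+\alpha-4\sigma)}.
\]

Let $S\subset P$ be $(y,\delta)$-flat, and let $j$ be a comb step for $x\in S$. All points of $S$ in the level $j$ cell of $x$ lie in the same comb, because they have the same class number. By flatness their column indices differ by at most $3$, so they lie in one column. Thus $d_j(x)\leq\delta^{-\alpha}$. If the comb has label $v$ and $S$ is $(v,1/10)$-free, then $d_j(x)=1$. Indeed, replacing the base points of two children by any other points in them changes the direction of their difference by less than $1/20$.

At the remaining steps, of which there are at most $2\eta n$, we have $d_j(x)\leq\delta^{-s}$. By \eqref{kraft}, $\#S\leq\delta^{-n(\alpha+\sigma)}$, and $\#S\leq\delta^{-n(\alpha-\gamma+\sigma)}$ if $S$ is $(v,1/10)$-free.

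Let $K^1$ be modelled on $P$ with accuracy $\min\{\delta/4,1/100\}$. For large $n$ its dimension is at least $1+\alpha-5\sigma$. The conclusion follows from (T1), with $y_1=y$ and $\varepsilon_1=\delta/2$.
\end{proof}

\subsection{Proof of Theorem \ref{general} and Corollary \ref{arcs}}\label{generalproof}

We assume that $\dimB E>1$ until we come to part (3).

\medskip
\emph{Step 1: choice of two Cantor sets.} Take $K^1$ from Proposition \ref{comb}, and let $s_1>1$ be its dimension. Fix an integer $q$ with $C_d\leq q^{\gamma/100}$, so large that every $(y_1,\varepsilon_1)$-flat subset of $K^1$ of spread at most $4\sqrt d\,q$ has at most $q^{\alpha+\gamma/50}$ points, and at most $q^{\alpha-\gamma+\gamma/50}$ points if it is $(v,1/8)$-free. Let $\beta$ be given by Lemma \ref{gain2}, decreased if necessary so that $\beta<s_1-1$. It is essential that $\beta$ is fixed before the next construction.

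Apply Corollary \ref{flat} to $K^1$, using a cell $Y_u$ whose elements are all within angle $\varepsilon_1/4$ of $y_1$, and
\[
a=s_1-1+\frac\beta{10},\qquad s'=s_1-\frac\beta{10},\qquad\eta_0=\min\Big\{\frac{\varepsilon_1}8,\frac1{8\sqrt d\,q}\Big\}.
\]
We obtain $y_2\in Y_u$, $\varepsilon_2>0$ and a tree $K^2$ whose dimension $s$ satisfies
\begin{equation}\label{exponents}
\alpha-\gamma/10\leq a<s-1+\beta/5.
\end{equation}
Put $\varepsilon=\min\{\varepsilon_1,\varepsilon_2\}/8$. From now on, \emph{flat} means $(y_2,\varepsilon)$-flat.

Write $y_2=z-x_0$ with $z\in E$. By recurrence, $E$ contains arbitrarily accurate copies of $K^2$ in arbitrarily small balls about $z$ and $x_0$. Map these into $F$ by a sufficiently accurate copy of $E$. This gives sets $K,K'\subset F$ which are $\min\{\varepsilon/2,1/100\}$-copies of $K^2$, such that for all $x,y$ in their respective convex hulls, $|x-y|\asymp1$ and $x-y$ is within angle $\varepsilon/2$ of $y_2$. Let $\mu,\mu'$ be the images of the natural measure of $K^2$. For each $\rho\leq1$, both sets are partitioned into cells of diameter at most $\rho$, mutual distance $\gtrsim\rho$ and measure $\asymp\rho^s$.

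A flat subset $S$ of $K$ or $K'$ pulls back to a $(y_2,2\varepsilon)$-flat subset of $K^2$, so $\#S\lesssim(\spr S)^a$. If $\spr S\leq\sqrt d\,q$, then by (T2) it pulls back further to a $(y_1,\varepsilon_1)$-flat subset of $K^1$ of spread at most $4\sqrt d\,q$. This subset is $(v,1/8)$-free if $S$ is $(v,1/4)$-free. Hence every flat $S$ with $\spr S\leq\sqrt d\,q$ satisfies \eqref{branch}.

For $x,x'\in K$ and $y\in K'$ we have
\[
|x-y|^2-|x'-y|^2=2(x-x')\cdot\Big(\frac{x+x'}2-y\Big).
\]
If the left side is $O(\rho)$ and $|x-x'|$ exceeds a large multiple of $\rho$, then $\{x,x'\}$ is flat. A set with separation $\gtrsim\rho$ splits into $O(1)$ sets whose separation is any prescribed multiple of $\rho$. We deduce the following, together with the same statement with $K$ and $K'$ interchanged.
\begin{itemize}
\item[(S)] Let $y\in K'$ and $\rho\leq R$. Suppose that $S\subset K$ has diameter at most $R$ and separation $\gtrsim\rho$, and that $|x-y|^2$ varies by $O(\rho)$ on $S$. Then $S$ is a union of $O(1)$ flat sets, and $\#S\lesssim(R/\rho)^a$.
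\end{itemize}

\medskip
\emph{Step 2: the Fourier estimate.} Let $\chi$ be a smooth function supported in $\{1/2\leq|\xi|\leq2\}$. For $\Lambda\geq1$, $t\in\R$ and a Borel function $g$ on $K'$ with $|g|\leq1$, put
\[
I_\Lambda(t)=\iint\!\int\chi(\xi/\Lambda)\,e^{i\xi(|x-y|^2-t)}\,d\xi\;g(y)\,d\mu(x)\,d\mu'(y).
\]
We claim that, uniformly in $t$ and $g$,
\begin{equation}\label{key}
|I_\Lambda(t)|\lesssim\Lambda^{-\beta/15}.
\end{equation}

Put $N=\Lambda^{1/3}$, $R=N^{-1}$ and $r=N^{-2}$. The inner integral is $O(N^{-100})$ whenever $\big||x-y|^2-t\big|\geq r$. We may therefore discard any part of $K\times K'$ on which this inequality holds.

Partition $K$ and $K'$ into cells $Q,Q'$ at scale $R$, with base points $x_Q,y_{Q'}$. Subdivide these into cells $p,p'$ at scale $r$, with base points $x_p,y_{p'}$. We need only consider pairs $(Q,Q')$ with $|x_Q-y_{Q'}|^2=t+O(R)$. By (S), there are $\lesssim N^{s+a}$ such pairs.

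Fix one of them. On $Q\times Q'$ we have the identity
\[
|x-y|^2=f(x)+f'(y)-2(x-x_Q)\cdot(y-y_{Q'}),
\]
where $f(x)=|x-y_{Q'}|^2$ and $f'(y)=|x_Q-y|^2-|x_Q-y_{Q'}|^2$. The last term is $O(R^2)=O(r)$. Sort the cells $p\subset Q$ into $O(N)$ groups $T$ according to $\lfloor f(x_p)/r\rfloor$, and the cells $p'\subset Q'$ into groups $T'$ according to $\lfloor f'(y_{p'})/r\rfloor$. For each $T$, all but $O(1)$ of the groups $T'$ may be discarded. By (S), each group has $\lesssim N^a$ members, and its base points form $O(1)$ flat sets.

Fix $T$ and $T'$. For $x\in p$ and $y\in p'$,
\begin{align*}
(x-x_Q)\cdot(y-y_{Q'})={}&(x_p-x_Q)\cdot(y_{p'}-y_{Q'})\\
&+(x-x_p)\cdot(y-y_{Q'})+(x_p-x_Q)\cdot(y-y_{p'}).
\end{align*}
Since $rR=1/\Lambda$, the last two terms are removed by \eqref{taylor}. It remains to bound expressions of the form
\begin{equation}\label{bilinear}
\int_{\Lambda/2\leq|\xi|\leq2\Lambda}\Big|\sum_{p\in T}\sum_{p'\in T'}\Phi_p(\xi)\,\Phi'_{p'}(\xi)\,e^{-2i\xi(x_p-x_Q)\cdot(y_{p'}-y_{Q'})}\Big|\,d\xi,
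\end{equation}
where $\Phi_p(\xi)=\int_pg_1e^{i\xi f}\,d\mu$ and $\Phi'_{p'}(\xi)=\int_{p'}g_2e^{i\xi f'}\,d\mu'$, with $|g_1|,|g_2|\leq1$.

After rescaling by $1/R$, the base points are $\gtrsim1/N$ apart and the frequency has size $2|\xi|R^2\asymp N$. By \eqref{exponents}, Lemma \ref{gain2} applies to each pair of flat pieces with $M\asymp N^a$. So for every $\xi$, the matrix of exponentials in \eqref{bilinear} has norm $\lesssim N^{a-\beta}$.

Next, (S) shows that the part of $p$ on which $f$ lies in a given interval of length $2/\Lambda$ has measure $\lesssim N^a\Lambda^{-s}$. By \eqref{fejer1},
\[
\int_{|\xi|\leq2\Lambda}|\Phi_p(\xi)|^2\,d\xi\lesssim\Lambda\,r^s\,N^a\Lambda^{-s}=N^{3+a-5s},
\]
and the same bound holds for $\Phi'_{p'}$. By Cauchy--Schwarz in $\xi$, the quantity \eqref{bilinear} is $\lesssim N^{a-\beta}\cdot N^a\cdot N^{3+a-5s}$. Summing over the $O(N)$ pairs $(T,T')$ and the $O(N^{s+a})$ pairs $(Q,Q')$, and using \eqref{exponents}, we obtain
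\[
|I_\Lambda(t)|\lesssim N^{4(a-s+1)-\beta}+N^{-100}\lesssim N^{-\beta/5}.
\]
This proves \eqref{key}.

\medskip
\emph{Step 3: conclusions.} Let $\chi$ generate a dyadic partition of unity, and take $g=1$. Then \eqref{key} says that the Littlewood--Paley pieces of the distribution of $|x-y|^2$ under $\mu\times\mu'$ are uniformly $O(\Lambda^{-\beta/15})$. This distribution therefore has a H\"older continuous density. So does the distribution of $|x-y|$, because $|x-y|\asymp1$. The density is positive on some interval. That interval lies in the support of the distribution, and hence in the compact set $D(K\cup K')\subset D(F)$. This proves (1).

Let $h_{\Lambda,y}$ be the Littlewood--Paley piece at frequency $\Lambda$ of the image of $\mu$ under $x\mapsto|x-y|^2$. Choosing $g$ suitably for each $t$ and $\Lambda$, we get from \eqref{key} that
\[
\int|h_{\Lambda,y}(t)|\,d\mu'(y)\lesssim\Lambda^{-\beta/15}.
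\]
Integrate over a bounded open interval containing all the squared distances, and sum over dyadic $\Lambda$. For $\mu'$-almost every $y$ the Littlewood--Paley series converges in $L^1$ on this interval, so the image measure is absolutely continuous. This proves (2).

For (3) we need only assume that $\dimB E>0$. Take a tree in $E$ of dimension $s$ close to $\dimB E$, and apply Corollary \ref{flat} with $a$ close to $\max\{s-1,0\}$ and $s'$ close to $s$. Place two copies $K,K'$ of the resulting tree in $F$ as in Step 1. Then (S) holds for the same reason as before. So for $y\in K'$, the image of $\mu$ under $x\mapsto|x-y|^2$ gives mass $\lesssim\rho^{s'-a}$ to each interval of length $\rho\leq1$. The mass distribution principle gives $\dimH D(F)\geq s'-a$, which is as close as we like to $\min\{1,\dimB E\}$.

Finally we prove Corollary \ref{arcs}, with $E$ given by Proposition \ref{rec}. A planar set whose differences miss an open arc of directions lies on a Lipschitz graph. Since $\dimB E>1$, we may therefore choose the points $x_0,z_0$ in the construction of $Y$ so that the direction of $z_0-x_0$ is in the interior of $C$. If $Y$ and $\varepsilon$ are small enough, then $x-y$ has direction in $C$ for all $x\in K$ and $y\in K'$. The interval found above then lies in $D_C(F_A)$. \qed

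\subsection{Proof of Proposition \ref{rec}}\label{recproof}

Choose a sequence in $\Sigma_A$ which codes a point of $U$, and call its first symbol $0$. A finite word $u$ is a \emph{loop} if it begins with $0$ and $u0$ is admissible. By transitivity, every admissible word beginning with $0$ extends to a loop after adding boundedly many symbols. In particular there is a loop $\mathbf a$ with $S_{\mathbf a}(X)\subset U$.

Let $\mathcal W$ be the set of loops beginning with $\mathbf a$, which is closed under concatenation. Let $F'\subset F_A$ be the set coded by the sequences beginning with $\mathbf a$. Then $S_u(F')\subset F'$ for all $u\in\mathcal W$. Transitivity gives $\dimH F'=\dimH F_A$. By bounded distortion, each ball of radius $r\leq1$ centred in $F'$ contains $S_u(X)$ for some $u\in\mathcal W$ with $\Lip^-(S_u)\gtrsim r$.

We linearise $S_{\mathbf a}$ by Koenigs' method. Let $p\in F'$ be its fixed point, and write $DS_{\mathbf a}(p)=T=\lambda O$ with $0<\lambda<1$ and $O$ orthogonal. The maps $\phi_k=T^{-k}(S_{\mathbf a}^k-p)$ are $L$-bi-Lipschitz on $X$, and
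\[
|\phi_{k+1}(x)-\phi_k(x)|\lesssim\lambda^{-k}|S_{\mathbf a}^k(x)-p|^2\lesssim\lambda^k.
\]
They converge to a bi-Lipschitz map $\phi$, conformal on $U$, with $\phi(p)=0$, $D\phi(p)=I$ and $\phi\circ S_{\mathbf a}=T\phi$. Put $E=\phi(F')$, so that $\dimH E=\dimH F_A$.

There are arbitrarily large $k$ for which $O^k$ is as close as we like to $I$. For suitable such $k$, the map $\phi^{-1}\circ T^k$ is an $\eta$-copy of $E$, and its image is $S_{\mathbf a}^k(F')\subset F_A$. It remains to show that $E$ is recurrent.

For $u\in\mathcal W$ put $\psi_u=\phi\circ S_u\circ\phi^{-1}$, and write $D\psi_u(0)=\lambda_uO_u$ with $O_u$ orthogonal. The maps $\psi_u/\lambda_u$ are conformal and uniformly bi-Lipschitz. Their second derivatives are therefore uniformly bounded near $0$, by Cauchy's estimates if $d=2$ and because they are M\"obius if $d\geq3$.

Let $u,u'\in\mathcal W$ and $w=u\mathbf a^ku'\mathbf a^k$, so that $\psi_w=\psi_u\circ T^k\circ\psi_{u'}\circ T^k$. In this composition both $\psi_u$ and $\psi_{u'}$ are evaluated within distance $\lesssim\lambda^k$ of $0$. Hence, for large $k$ and all $z,z'\in\phi(X)$,
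\begin{equation}\label{almost}
\Big|\frac{\psi_w(z)-\psi_w(z')}{\lambda_u\lambda_{u'}\lambda^{2k}}-O_uO^kO_{u'}O^k(z-z')\Big|\lesssim\lambda^k|z-z'|,
\end{equation}
uniformly in $u$ and $u'$. Letting $k\to\infty$ with $O^k\to I$, we see that the closure $\mathcal G$ of $\{O_u:u\in\mathcal W\}$ is closed under multiplication. Being a compact semigroup of orthogonal matrices, it is a group.

Given $\eta>0$, choose a finite set $\mathcal W_0\subset\mathcal W$ such that $\{O_{u'}:u'\in\mathcal W_0\}$ is $(\eta/4)$-dense in $\mathcal G$. Choose $k$ such that $\|O^k-I\|\leq\eta/4$ and the right side of \eqref{almost} is at most $\eta|z-z'|/4$.

Let $x\in E$ and $r\leq1$. There is $u\in\mathcal W$ with $\psi_u(E)\subset E\cap B(x,r)$ and $\lambda_u\gtrsim r$. Since $\mathcal G$ is a group, there is $u'\in\mathcal W_0$ with $\|O_uO_{u'}-I\|\leq\eta/4$. By \eqref{almost}, $\psi_w$ is an $\eta$-copy of $E$ with image in $\psi_u(E)$. Its ratio is $\lambda_u\lambda_{u'}\lambda^{2k}\geq cr$, where $c$ does not depend on $x$ or $r$. Thus $E$ is recurrent. \qed

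\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

\bibitem{Ba} B. B\'ar\'any, On some non-linear projections of self-similar sets in $\R^3$, arXiv:1503.00891.

\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, Falconer's conjecture through descent and chaining, arXiv:2611.14867.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, Spread-out Furstenberg sets II: general configurations and fractal restricted projections, arXiv:2610.13682.

\bibitem{DJ} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, \emph{Anal. PDE} \textbf{11} (2018).

\bibitem{Fa} K. J. Falconer, On the Hausdorff dimensions of distance sets, \emph{Mathematika} \textbf{32} (1985).

\bibitem{FP} J. M. Fraser and M. Pollicott, Micromeasure distributions and applications for conformally generated fractals, arXiv:1502.05609.

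\bibitem{GLW} S. Gan, B. Liu and S. Wu, Lebesgue measure of distance sets and $L^2$ ball inflation, arXiv:2610.05015.

\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} \textbf{175} (2012).

\bibitem{MS} P. Mattila and P. Sj\"olin, Regularity of distance measures and sets, \emph{Math. Nachr.} \textbf{204} (1999).

\bibitem{MT} A. McDonald and K. Taylor, Finite point configurations in products of thick Cantor sets and a robust nonlinear Newhouse gap lemma, arXiv:2111.09393.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, \emph{Ann. of Math.} \textbf{154} (2001).

\bibitem{OA} OpenAI, The Falconer distance conjecture in all dimensions, preprint (2026), github.com/openai/math.

\bibitem{O1} T. Orponen, On the distance sets of self-similar sets, \emph{Nonlinearity} \textbf{25} (2012).

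\bibitem{O2} T. Orponen, On the projections of Ahlfors regular sets in the plane, arXiv:2410.06872.

\bibitem{PS} Y. Peres and P. Shmerkin, Resonance between Cantor sets, \emph{Ergodic Theory Dynam. Systems} \textbf{29} (2009).

\bibitem{Sh} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} \textbf{24} (2014).

\end{thebibliography}

\end{document}
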